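\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\divi}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{mproblem}[theorem]{Main Problem}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
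\newtheorem{remark}[theorem]{Remark}

\title{Point configurations and omitted values of algebroid curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hyperplanes that a Zariski dense $d$-valued holomorphic curve in $\PP^n$ can omit. For $n=1$ the maximal number is $2d$, and for $d=1$ it is $n+1$. Griffiths' conjecture predicts the upper bound $2d+n-1$ in general, while the classical methods give $d(n+1)$. We prove that for $n\geqslant 2$ and general hyperplanes the maximal number lies between $d+n$ and $d+c_n$, with $c_n$ explicit and independent of $d$. So for large $d$ the predicted bound holds, and is about twice the truth. The maximal sum of defects, in contrast, is shown to be $2d+O_n(1)$. In the plane we prove the predicted bound for every $d$ and for arbitrary curves in place of lines; more generally, we establish the holomorphic form of Levin's General Conjecture for $\PP^2$.
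\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be a connected Riemann surface with a proper holomorphic map $\pi\colon Y\to\CC$ of degree at most $d$. A holomorphic map $f\colon Y\to\PP^n$ is called a \defi{$d$-valued curve}, or an algebroid curve. We say that $f$ is \defi{nondegenerate} if its image is Zariski dense, and that $f$ \defi{omits} a hypersurface if its image is disjoint from it. In Vojta's dictionary, a $d$-valued curve omitting a divisor corresponds to an infinite set of integral points of degree at most $d$. The quantitative version of omitting a hyperplane $H$ is the \defi{defect} $\delta_f(H)\in[0,1]$, which equals $1$ when $H$ is omitted. We consider the following extension of Picard's problem.

\begin{mproblem}\label{main-prob}
How many hyperplanes in general position can a nondegenerate $d$-valued curve in $\PP^n$ omit? How large can the sum of their defects be?
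\end{mproblem}

Two cases are classical. For $n=1$ both answers are $2d$, by work of R\'emoundos, Selberg and Valiron (see \cite{Valiron}). For $d=1$ both answers are $n+1$, by work of Borel and Cartan \cite{Cartan}. Griffiths' conjecture predicts that both are at most $2d+n-1$ for all $n$ and $d$. The available methods give bounds that grow at least like $(n+1)d$; see Section~\ref{relation}.

For general hyperplanes we solve Main Problem~\ref{main-prob} up to an additive constant that depends only on the dimension. Here and below, a \defi{general} collection of $r$ hyperplanes is one that belongs to a dense Zariski open set of collections, depending only on $n$, $d$ and $r$. Put
\[
c_n=n^2(n+1)(2n^2+2n-1).
\]

\begin{theorem}\label{main-omitted}
Let $n\geqslant 2$ and $d\geqslant 1$.
\begin{enumerate}
\item A nondegenerate $d$-valued curve in $\PP^n$ omits at most $d+c_n$ members of a general collection of hyperplanes.
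\item Any $d+n$ hyperplanes in general position are omitted by some nondegenerate $d$-valued curve.
\end{enumerate}
\end{theorem}

In particular, the predicted bound on omitted hyperplanes holds for general collections as soon as $d\geqslant c_n$. It is far from optimal: the coefficient of $d$ drops from $2$ to $1$ on passing from the line to any higher dimension. For defects there is no such drop.

\begin{theorem}\label{main-defects}
Let $n\geqslant 2$ and $d\geqslant 1$.
\begin{enumerate}
\item If $H_1,\dots,H_r$ is a general collection of hyperplanes in $\PP^n$, then every nondegenerate $d$-valued curve $f$ satisfies
\[
\sum_{i=1}^r\delta_f(H_i)\leqslant 2d+2c_n.
\]
\item For any $2d+n-1$ hyperplanes in general position, there is a nondegenerate $d$-valued curve for which all of them have defect $1$.
\end{enumerate}
\end{theorem}

Thus the two halves of Main Problem~\ref{main-prob} have different answers, and Theorem~\ref{main-omitted} cannot be deduced from a defect relation.

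In the plane we need neither generality nor a lower bound on $d$, and the lines can be replaced by arbitrary curves. The next theorem is the holomorphic form, for $\PP^2$, of Levin's General Siegel-type Conjecture \cite[Section~5.2]{Levin}.

\begin{theorem}\label{main-plane}
Let $D_1,\dots,D_r$ be nonzero effective divisors on $\PP^2$, no $m+1$ of which have a common point. If a nondegenerate $d$-valued curve omits all of them, then
\[
r\leqslant m+\frac{m(2d-1)}{2}.
\]
\end{theorem}

The divisors may be singular or tangent, and may share components. For $m=2$ the bound is $2d+1$, as predicted. For normal crossing divisors it can be lowered by one, and this is the case $n=2$ of a statement valid in all dimensions.

\begin{theorem}\label{main-snc}
Let $n,d\geqslant 2$. A simple normal crossing divisor in $\PP^n$ that is omitted by a nondegenerate $d$-valued curve has at most $dn$ irreducible components.
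\end{theorem}

\begin{remark}
By Theorems~\ref{main-omitted}(2) and~\ref{main-snc}, the maximal number of lines in general position omitted by a nondegenerate two-valued curve in $\PP^2$ is exactly $4$. For the other pairs $n,d\geqslant 2$ we do not determine the exact number. Nor do we prove the predicted defect bound with its exact constant term, or the predicted bound on omitted hyperplanes for all arrangements and all $d$ when $n\geqslant 3$. See Section~\ref{sec:questions}.
\end{remark}

The proof of Theorem~\ref{main-omitted} depends on how the $d$ values of $f$ over a point of $\CC$ sit in $\PP^n$. If they impose many conditions on forms of a certain fixed degree, then a Castelnuovo-type estimate shows that $\pi$ has little ramification, and Cartan's method applies. If they impose few conditions, then they move in a subvariety of $\Sym^d\PP^n$ of dimension at most $d+c_n$. In that case they are parametrized by an algebraic torus, and we conclude by taking traces of logarithmic forms.

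\subsection{Relation to previous work}\label{relation}
Let $T_f$ be the characteristic function of $f$, and let $N_{\mathrm{ram}}$ be the counting function of the ramification of $\pi$. Griffiths' conjectural second main theorem \cite{Griffiths}, in its form for ramified covers (see \cite{Vojta}), bounds the total proximity to hyperplanes in general position by $(n+1+\varepsilon)T_f+N_{\mathrm{ram}}$. When $f$ separates the sheets of $\pi$, one has $N_{\mathrm{ram}}\leqslant(2d-2)T_f+O(1)$. This leads to the prediction quoted above.

\begin{conjecture}\label{conj}
For a nondegenerate $d$-valued curve in $\PP^n$, the defects of hyperplanes in general position sum to at most $2d+n-1$. In particular, at most $2d+n-1$ of them are omitted.
\end{conjecture}

Levin's conjecture \cite{Levin} on integral points of degree $d$ has the same threshold for hyperplanes, and extends it to arbitrary divisors.

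The second main theorem that is known on covers \cite{Stoll} has $\binom{n+1}{2}N_{\mathrm{ram}}$ in place of $N_{\mathrm{ram}}$. It bounds the sum of defects by $n+1+n(n+1)(d-1)$. Passing to the symmetric power (compare \cite{Ru}) and using the theorem of Eremenko and Sodin \cite{ES} gives the bound $2dn$. The dimension estimate of Noguchi and Winkelmann \cite{NW}, applied on $\Sym^d\PP^n$, shows that at most $d(n+1)$ hyperplanes are omitted. These are the best earlier bounds that we know.

For entire curves on surfaces, Guo, Hou and Xie \cite{GHX} have recently proved the logarithmic Green--Griffiths--Lang conjecture, and a sharp second main theorem is given in \cite{SMT}. We do not use these results. A version of the latter for ramified covers would overlap with Theorem~\ref{main-plane}. Note, however, that the entire curve attached to a $d$-valued curve in $\PP^2$ can have Zariski closure of dimension as large as $2d$.

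Our main analytic input is the degeneracy theorem of Noguchi, Winkelmann and Yamanoi \cite{NWY}. They deduced from it the analogue of Theorem~\ref{main-snc} for $d=1$, where one assumes in addition that the divisor has degree at least $n+2$. Parametrizing cycles of degree $d$ by a group, and then counting the conditions they impose on linear systems, is a technique of Abramovich--Harris \cite{AH} and Kadets--Vogt \cite{KV} for points of low degree on curves. The use of traces of differential forms goes back to Mumford \cite{Mumford}, and is combined with interpolation in work on degrees of irrationality such as \cite{BCD}. Matroid partitions were applied to the regularity of point sets by Nagel and Trok \cite{NT}.

\subsection{Structure of the paper}
Section~\ref{sec:BO} attaches to $f$ a subvariety of $\Sym^d\PP^n$ and gives a criterion for it to be parametrized by a torus. Section~\ref{sec:traces} bounds the degree of a normal crossing divisor avoided by such a family, and proves Theorem~\ref{main-snc}. Section~\ref{sec:configurations} contains the dichotomy for point configurations and the upper bounds in Theorems~\ref{main-omitted} and~\ref{main-defects}. Section~\ref{sec:extremal} constructs the curves that give the lower bounds. Theorem~\ref{main-plane} is proved in Section~\ref{sec:plane}, and Section~\ref{sec:questions} lists what remains open.

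\subsection{Notation}
Varieties are complex and irreducible, and $n\geqslant 2$ throughout. The coordinate on $\CC$ is $z$. Since $Y$ is not compact, $f$ lifts to a holomorphic map $Y\to\CC^{n+1}\setminus\{0\}$, which we also call $f$. For a function $u$ and a divisor $E$ on $Y$, and for $\rho>1$, set
\[
M(\rho,u)=\frac{1}{\deg\pi}\int_{|z|=\rho}\ \sum_{\pi(y)=z}u(y),\qquad
N(\rho,E)=\frac{1}{\deg\pi}\int_1^\rho\deg\big(E|_{\{|\pi|\leqslant t\}}\big)\frac{dt}{t},
\]
where the circle carries its invariant probability measure. Jensen's formula, applied to the norm of a nonzero meromorphic function $g$ on $Y$, gives $M(\rho,\log|g|)=N(\rho,\divi g)+O(1)$. We put
\[
T_f(\rho)=M(\rho,\log\|f\|),\qquad
\delta_f(H)=1-\limsup_{\rho\to\infty}\frac{N(\rho,f^*H)}{T_f(\rho)}.
\]
The ramification divisor of $\pi$ is $R_\pi$. For a finite set $\Gamma\subset\PP^n$, the number of conditions that $\Gamma$ imposes on forms of degree $k$ is $h_\Gamma(k)$.

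\section{Corollaries of Bloch--Ochiai}\label{sec:BO}

The map $(\pi,f)\colon Y\to\CC\times\PP^n$ is proper, so its image is an irreducible analytic curve. Replacing $Y$ by the normalization of this curve changes neither $f(Y)$ nor the defects, and does not increase $\deg\pi$. All our upper bounds increase with $d$, so we may work in the following situation.

\begin{setup}\label{setup}
The curve $f\colon Y\to\PP^n$ is nondegenerate, $\pi$ has degree exactly $d$, and $f$ is injective on $\pi^{-1}(z)$ for all $z$ outside a discrete set. We write
\[
F\colon\CC\to\Sym^d\PP^n,\qquad F(z)=\sum_{\pi(y)=z}[f(y)],
\]
counting $y$ with multiplicity, and we let $Z$ be the Zariski closure of $F(\CC)$.
\end{setup}

Embed $\Sym^d\PP^n$ in the projective space of lines in $\Sym^d\CC^{n+1}$ by multiplying vectors. Then $F$ has the nowhere vanishing holomorphic lift $\prod_{\pi(y)=z}f(y)$, and so
\begin{equation}\label{eq:heights}
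T_F=d\,T_f+O(1).
\end{equation}
A form $Q$ of degree $e$ on $\PP^n$ has a \defi{norm} $\Nm Q$, the section of $\calO(e)$ on $\Sym^d\PP^n$ given by $\sum[P_j]\mapsto\prod Q(P_j)$. It vanishes exactly on the cycles that meet $\{Q=0\}$. The norm of a linear form is a linear form on $\Sym^d\CC^{n+1}$.

\begin{lemma}\label{lem:incidence}
In Setup~\ref{setup}, let $I\subset Z\times\PP^n$ be the Zariski closure of $(F\circ\pi,f)(Y)$. Then $I$ is irreducible, $I\to\PP^n$ is surjective, and $I\to Z$ is finite of degree $d$. A general cycle in $Z$ is reduced, and the fiber of $I$ over it is its support. In particular $\dim Z\geqslant n$.
\end{lemma}
\begin{proof}
The first two claims hold because $Y$ is connected and $f$ is nondegenerate. The variety $I$ lies in the set of pairs $(c,P)$ with $P$ in the support of $c$. So $I\to Z$ is finite, and its fibers have at most $d$ points. The constructible subset of $Z$ over which they have exactly $d$ points contains $F(z)$ for all $z$ outside a discrete set. It is therefore dense, and contains a dense open set.
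\end{proof}

The next statement combines three known results. The first assertion is the logarithmic Bloch--Ochiai theorem \cite{Noguchi}. By the Main Theorem of \cite{NWY}, the logarithmic Kodaira dimension of $V$ is then not positive, and the second assertion follows from \cite[Theorems~26 and~27]{Kawamata}.

\begin{theorem}\label{thm:NWY}
Let $V$ be a normal variety with a finite morphism $\nu$ to an algebraic torus. Suppose that some holomorphic map $\CC\to V$ has Zariski dense image. Then $\nu(V)$ is a translate of a subtorus, and $V\to\nu(V)$ is \'etale. In particular, $V$ is isomorphic to a torus.
\end{theorem}

\begin{definition}
Let $D\subset\PP^n$ be a hypersurface. A \defi{toric family} of degree $d$ in $\PP^n\setminus D$ consists of an algebraic torus $G$, a variety $W$, a finite surjective morphism $p\colon W\to G$ of degree $d$, and a dominant morphism $q\colon W\to\PP^n\setminus D$ that is injective on a general fiber of $p$.
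\end{definition}

\begin{proposition}\label{prop:toric}
In Setup~\ref{setup}, suppose that $f$ omits the hypersurfaces $D_1,\dots,D_r$, and that no cycle in $Z$ meets all of them. Then there is a toric family $(G,W,p,q)$ of degree $d$ in $\PP^n\setminus\bigcup D_i$.

Moreover, let $Q_1,\dots,Q_r$ be forms of a common degree with zero sets $D_1,\dots,D_r$. Then the norms under $p$ of the functions $q^*(Q_i/Q_j)$ are constant multiples of characters of $G$, and these characters generate a group of rank $\dim G\geqslant n$.
\end{proposition}
\begin{proof}
By hypothesis, $\nu=(\Nm Q_1:\dots:\Nm Q_r)$ is a morphism $Z\to\PP^{r-1}$. It is finite, because $\nu^*\calO(1)$ is ample. The preimage $Z^\circ$ of the coordinate torus consists of the cycles that are disjoint from $\bigcup D_i$. It contains $F(\CC)$ and is finite over the coordinate torus. Let $G$ be the normalization of $Z^\circ$. As $F(\CC)$ is Zariski dense, $F$ lifts to $G$, and so $G$ is a torus by Theorem~\ref{thm:NWY}.

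Let $W$ be the component of $(G\times_ZI)_{\mathrm{red}}$ that dominates $G$, and let $p$ and $q$ be the projections to $G$ and $\PP^n$. This is a toric family by Lemma~\ref{lem:incidence}. The norms of the $q^*(Q_i/Q_j)$ are the ratios of the coordinates of $\nu$. They are units on $G$, hence constant multiples of characters. These characters have full rank because $\nu$ is finite.
\end{proof}

\section{Traces}\label{sec:traces}

In this section we show that a toric family can avoid only a normal crossing divisor of small degree. The result is false on $\PP^1$, where the complement of $2d$ points is a degree $d$ cover of $\Gm$. This accounts for the change of coefficient in Theorem~\ref{main-omitted}.

\begin{lemma}\label{lem:trace}
Let $D\subset\PP^n$ be a simple normal crossing divisor, let $(G,W,p,q)$ be a toric family in $\PP^n\setminus D$, and let $\omega\in H^0(\PP^n,\Omega^n(\log D))$. Then $\Tr_p(q^*\omega)$ is a translation invariant $n$-form on $G$.
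\end{lemma}
\begin{proof}
Let $\bar G=(\PP^1)^{\dim G}$, with boundary $\partial=\bar G\setminus G$. Choose a smooth projective model $\bar W$ of $W$ on which $p$ and $q$ define morphisms $\bar p$ and $\bar q$, and such that $E=\bar p^{-1}(\partial)$ has simple normal crossings. Since $W$ is finite over $G$, the birational map from $\bar W\setminus E$ to $W$ is a morphism. Hence $\bar q^{-1}(D)\subset E$, and $\bar q^*\omega$ is a section of $\Omega^n_{\bar W}(\log E)$.

Near a general point of any prime divisor of $\bar G$, the map $\bar p$ is finite, and in suitable analytic coordinates it is a disjoint union of maps $(t_1,t_2,\dots)\mapsto(t_1^k,t_2,\dots)$. The trace under such a map preserves regular forms, and also forms with a logarithmic pole along $t_1=0$. So $\Tr_p(q^*\omega)$ is a section of $\Omega^n_{\bar G}(\log\partial)$ outside codimension two, and therefore everywhere. This bundle is trivialized by the invariant forms.
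\end{proof}

\begin{proposition}\label{prop:degree}
Let $D\subset\PP^n$ be a simple normal crossing divisor. If there is a toric family of degree $d$ in $\PP^n\setminus D$, then $\deg D\leqslant d+n$.
\end{proposition}
\begin{proof}
Suppose that $e=\deg D-n-1\geqslant d$. Fix an isomorphism $\calO(e)\simeq\Omega^n(\log D)$, and write $\omega_\Phi$ for the $n$-form attached to a form $\Phi$ of degree $e$. Fix a nonzero form $\Phi_0$ of degree $e$. The map $q$ is dominant and $p$ is generically \'etale. So there is an invariant $n$-vector field $\xi$ on $G$ such that the rational function $\theta=\langle q^*\omega_{\Phi_0},p^*\xi\rangle$ on $W$ is nonzero.

By Lemma~\ref{lem:trace}, the function $\lambda(\Phi)=\langle\Tr_p(q^*\omega_\Phi),\xi\rangle$ on $G$ is constant. Thus, for all $g$ in a dense open set $G_0\subset G$ and all $\Phi$,
\begin{equation}\label{eq:abel}
\lambda(\Phi)=\sum_{w\in p^{-1}(g)}\theta(w)\,\frac{\Phi}{\Phi_0}\big(q(w)\big).
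\end{equation}
Since $W$ is irreducible, we may assume that for $g\in G_0$ all the numbers $\theta(w)$ are finite and nonzero, and that the $d$ points $q(w)$ are distinct and lie outside $\{\Phi_0=0\}$.

Choose $g\in G_0$, with points $P_1,\dots,P_d$. Let $\Lambda$ be the union of $P_1$ and the lines $P_1P_j$ for $j\geqslant2$. Because $n\geqslant 2$, the set $p(q^{-1}(\Lambda))$ is a proper closed subset of $G$. Choose $g'\in G_0$ outside it, with points $P_1',\dots,P_d'$. For $j\geqslant2$ the line $P_jP_j'$ does not pass through $P_1$, so some linear form vanishes at $P_j$ and $P_j'$ but not at $P_1$. Some linear form also vanishes at $P_1'$ but not at $P_1$. Let $\Phi$ be the product of these $d$ linear forms and of $e-d$ further linear forms that do not vanish at $P_1$. Then \eqref{eq:abel} gives $\lambda(\Phi)\neq0$ at $g$, and $\lambda(\Phi)=0$ at $g'$. This is a contradiction.
\end{proof}

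\begin{proof}[Proof of Theorem~\ref{main-snc}]
Suppose that the divisor $D$ has more than $dn$ components, and pass to Setup~\ref{setup} with some degree $d'\leqslant d$. A point lies on at most $n$ components, so no cycle of degree $d'$ meets all of them. Propositions~\ref{prop:toric} and~\ref{prop:degree} give $dn<\deg D\leqslant d+n$, which is impossible for $n,d\geqslant2$.
\end{proof}

\section{Point configurations}\label{sec:configurations}

To apply Proposition~\ref{prop:toric} with only about $d$ hyperplanes, we need $Z$ to be much smaller than $\Sym^d\PP^n$. We show that it is, unless the defects are small for a different reason.

\subsection{Geometric considerations}
The first lemma is a version of Castelnuovo's estimate in which uniform position is replaced by transitivity.

\begin{lemma}\label{lem:castelnuovo}
Let $K$ be a field of characteristic zero, and let $\Gamma\subset\PP^n(\bar K)$ be a Galois orbit of $d$ points. Let $a\geqslant1$ and put $k=(a+1)\lceil d/h_\Gamma(a)\rceil$. Then $h_\Gamma(k)=d$.
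\end{lemma}
\begin{proof}
Consider the matroid on $\Gamma$ with rank function $\rk S=h_S(a)$. The Galois group acts transitively by automorphisms of this matroid. Let $B$ be a basis and let $S\subset\Gamma$. Every conjugate $\sigma B$ satisfies $|\sigma B\cap S|\leqslant\rk S$, and the average of the left side is $h_\Gamma(a)|S|/d$. Hence $|S|\leqslant t\cdot\rk S$ for all $S$, where $t=\lceil d/h_\Gamma(a)\rceil$. By Edmonds' theorem \cite{Edmonds}, a matroid with this property is a union of $t$ independent sets.

Fix $P\in\Gamma$, and write $\Gamma\setminus\{P\}=S_1\cup\dots\cup S_t$ with each $S_i$ independent. We claim that some form of degree $a+1$ vanishes on $S_i$ but not at $P$. This is clear if $S_i\cup\{P\}$ is independent. Otherwise there is a point $P'\in S_i$ such that $(S_i\setminus\{P'\})\cup\{P\}$ is independent. Take a form of degree $a$ vanishing on $S_i\setminus\{P'\}$ but not at $P$, and multiply it by a linear form vanishing at $P'$ but not at $P$. This proves the claim. The product of the $t$ forms has degree $k$ and vanishes at all points of $\Gamma$ except $P$.
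\end{proof}

From now on we fix
\begin{equation}\label{eq:constants}
a=2n(n+1)-2,\qquad b=\binom{a+2}{2}=n(n+1)(a+1),
\end{equation}
so that $c_n=nb$. Let $\Sigma_d\subset\Sym^d\PP^n$ be the closure of the set of reduced cycles $\Gamma$ with $h_\Gamma(a)<b$.

\begin{lemma}\label{lem:dimension}
We have $\dim\Sigma_d\leqslant d+(n-1)b$.
\end{lemma}
\begin{proof}
For a set $B$ of $h<b$ points, let $X_B$ be the common zero locus of the forms of degree $a$ that vanish on $B$. Then $X_B$ imposes at most $h$ conditions on forms of degree $a$. A surface imposes at least $b$ conditions, because it has a linear projection onto $\PP^2$. So $\dim X_B\leqslant1$.

If $h_\Gamma(a)=h<b$, then $\Gamma\subset X_B$ for some subset $B\subset\Gamma$ of size $h$. Such cycles therefore depend on at most $nh+(d-h)$ parameters.
\end{proof}

We can now say which collections of hyperplanes are general.

\begin{definition}\label{def:general}
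A collection of hyperplanes in general position is \defi{$d$-general} if, for every $d'\leqslant d$, each cycle in $\Sigma_{d'}$ meets at most $d'+c_n$ of them.
\end{definition}

This property passes to subcollections and to smaller values of $d$.

\begin{lemma}\label{lem:general}
The $d$-general collections of $r$ hyperplanes form a dense Zariski open set.
\end{lemma}
\begin{proof}
Fix $d'\leqslant d$, and consider the tuples of $d'+c_n+1$ hyperplanes such that no cycle in $\Sigma_{d'}$ meets all of them. It suffices to show that they form a nonempty open set. Openness holds because $\Sigma_{d'}$ is projective. Given a nonempty closed set of cycles, a general hyperplane misses a chosen cycle from each of its components. So the cycles in the set that meet the hyperplane form a closed set of smaller dimension. By Lemma~\ref{lem:dimension}, nothing is left of $\Sigma_{d'}$ after $d'+c_n+1$ such steps.
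\end{proof}

\subsection{Analytic considerations}
For $k=d-1$ the next lemma is the classical bound on ramification.

\begin{lemma}\label{lem:ramification}
In Setup~\ref{setup}, suppose that $h_\Gamma(k)=d$ for a general cycle $\Gamma\in Z$. Then
\[
N(\rho,R_\pi)\leqslant 2k\,T_f(\rho)+O(1).
\]
\end{lemma}
\begin{proof}
Write $\pi^{-1}(z)=\{y_1,\dots,y_d\}$. By hypothesis there are forms $\Phi_1,\dots,\Phi_d$ of degree $k$ such that the entire function
\[
\Delta(z)=\det\big(\Phi_i(f(y_j))\big)^2
\]
is not identically zero. It is the discriminant of $d$ sections of the locally free algebra $\pi_*\calO_Y$, so it is locally divisible by the discriminant of a basis. Hence $\divi\Delta\geqslant\pi_*R_\pi$. On the other hand, $\log|\Delta(z)|\leqslant2k\sum_j\log\|f(y_j)\|+O(1)$. The lemma follows from Jensen's formula.
\end{proof}

\begin{proposition}\label{prop:cartan}
Under the hypotheses of Lemma~\ref{lem:ramification}, any hyperplanes $H_1,\dots,H_r$ in general position satisfy
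\[
\sum_i\delta_f(H_i)\leqslant n+1+n(n+1)k.
\]
\end{proposition}
\begin{proof}
We may assume that $r\geqslant n+1$. Cartan's second main theorem on $Y$ (see \cite{Stoll}) says that, outside a set of $\rho$ of finite measure,
\begin{equation}\label{eq:SMT}
(r-n-1)T_f(\rho)\leqslant\sum_iN(\rho,f^*H_i)+\binom{n+1}{2}N(\rho,R_\pi)+O(\log T_f(\rho)+\log\rho).
\end{equation}
Since the coefficient of $N(\rho,R_\pi)$ matters, we recall the argument. Let $L_i$ be an equation of $H_i$, and let $\Wr(f)\not\equiv0$ be the Wronskian of the coordinates of $f$ with respect to $d/dz$. In a local coordinate $\zeta$ on $Y$, it is a holomorphic function times $(d\zeta/dz)^{\binom{n+1}{2}}$. So its polar divisor is at most $\binom{n+1}{2}R_\pi$. By general position, there is a constant $C$ with
\[
\|f\|^{r-n-1}\,|\Wr(f)|\leqslant C\prod_{i=1}^r|L_i(f)|\cdot\max_{|J|=n+1}\frac{|\Wr(f)|}{\prod_{i\in J}|L_i(f)|}.
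\]
Each quotient $\Wr(f)/\prod_{i\in J}L_i(f)$ is a polynomial in the functions $g^{(l)}/g$, where $g=L_i(f)/L_j(f)$. Take logarithms and apply $M(\rho,\cdot)$. Jensen's formula and the lemma on the logarithmic derivative for algebroid functions \cite{Valiron} give \eqref{eq:SMT}.

Since $\dim Z\geqslant2$, the curve $F$ is not rational, and so $T_f(\rho)/\log\rho\to\infty$ by \eqref{eq:heights}. Now divide \eqref{eq:SMT} by $T_f(\rho)$ and use Lemma~\ref{lem:ramification}.
\end{proof}

We arrive at the main result of this section.

\begin{theorem}\label{thm:dichotomy}
In Setup~\ref{setup}, at least one of the following holds:
\begin{enumerate}
\item\label{case:small} $Z\subset\Sigma_d$;
\item\label{case:large} the defects of any hyperplanes in general position sum to at most $d+c_n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $K=\CC(Z)$, and let $\Gamma\subset\PP^n(\bar K)$ be the geometric generic fiber of $I\to Z$. By Lemma~\ref{lem:incidence}, it is a Galois orbit of $d$ points. It has the same Hilbert function as a general cycle in $Z$. If $h_\Gamma(a)<b$, we are in case~\eqref{case:small}. Otherwise Lemma~\ref{lem:castelnuovo} shows that $h_\Gamma(k)=d$ for some $k\leqslant(a+1)\lceil d/b\rceil$. By Proposition~\ref{prop:cartan} and \eqref{eq:constants}, the sum of defects is at most
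\[
n+1+b\lceil d/b\rceil\leqslant d+n+b\leqslant d+c_n.\qedhere
\]
\end{proof}

\subsection{The upper bounds}

\begin{proof}[Proof of Theorem~\ref{main-omitted}(1)]
Suppose that $f$ omits $r>d+c_n$ members of a $d$-general collection. We may assume that we are in Setup~\ref{setup}. Each omitted hyperplane has defect $1$, so Theorem~\ref{thm:dichotomy} gives $Z\subset\Sigma_d$. By Definition~\ref{def:general}, no cycle in $Z$ meets all $r$ omitted hyperplanes. Proposition~\ref{prop:toric} then produces a toric family of degree $d$ in their complement, and Proposition~\ref{prop:degree} gives $r\leqslant d+n$. This is a contradiction.
\end{proof}

For defects, Theorem~\ref{thm:NWY} is replaced by the defect relation of Eremenko and Sodin. It is often quoted for hypersurfaces in general position in $\PP^m$. Their potential-theoretic theorem uses that assumption only through condition~\eqref{eq:ES} on the associated subharmonic functions, and we need it in this form.

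\begin{theorem}[{\cite{ES}; see also \cite{Eremenko}}]\label{thm:ES}
Let $F\colon\CC\to\PP^N$ be a nonconstant holomorphic curve, and let $\Lambda_1,\dots,\Lambda_r$ be linear forms that do not vanish identically on $F$. Suppose that
\begin{equation}\label{eq:ES}
\max_{i\in J}\log|\Lambda_i(F)|=\log\|F\|+O(1)\quad\text{on }\CC
\end{equation}
for every set $J$ of $m+1$ indices. Then $\sum_i\delta_F(\{\Lambda_i=0\})\leqslant2m$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main-defects}(1)]
Let the collection $H_i=\{L_i=0\}$ be $d$-general, and assume that we are in Setup~\ref{setup}. By Theorem~\ref{thm:dichotomy} we may assume that $Z\subset\Sigma_d$. Put $m=d+c_n$ and $\Lambda_i=\Nm L_i$. No $m+1$ of the $\Lambda_i$ have a common zero on the compact set $Z$, so \eqref{eq:ES} holds. We have $\divi\Lambda_i(F)=\pi_*f^*H_i$. Together with \eqref{eq:heights}, this shows that $\delta_F(\{\Lambda_i=0\})=\delta_f(H_i)$. Theorem~\ref{thm:ES} completes the proof.
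\end{proof}

\section{Extremal curves}\label{sec:extremal}

The lower bounds come from curves whose $d$ values lie on a moving line through a vertex of the arrangement.

\begin{proof}[Proof of Theorems~\ref{main-omitted}(2) and~\ref{main-defects}(2)]
Consider $n+s$ hyperplanes in general position, where $s=d$ or $s=2d-1$. Choose affine coordinates $x_1,\dots,x_{n-1},y$ in which the first $n$ hyperplanes are the hyperplane at infinity and $\{x_i=0\}$. The other $s$ do not pass through the common point of the first $n$. So they have equations $y=\ell_j(x)$, with pairwise distinct affine functions $\ell_1,\dots,\ell_s$.

Put $x_i=\exp(z^i)$ and $t=\exp(z^n)$. These $n$ functions are algebraically independent. Consider the equation
\begin{equation}\label{eq:example}
\prod_{j=1}^d\big(y-\ell_j(x)\big)-t\prod_{j=d+1}^s\big(y-\ell_j(x)\big)=0.
\end{equation}
It is monic of degree $d$ in $y$, with coefficients that are entire in $z$. Let $Y$ be the normalization of an irreducible component of the curve that it defines in $\CC^2$. Then $f=(x,y)$ is a $d$-valued curve, and it omits the first $n$ hyperplanes.

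Up to sign, the product of $y-\ell_j(x)$ over all $d$ roots of \eqref{eq:example} equals
\begin{equation}\label{eq:resultants}
t\prod_{i=d+1}^s(\ell_j-\ell_i)\quad\text{for }j\leqslant d,\qquad\qquad\prod_{i=1}^d(\ell_j-\ell_i)\quad\text{for }j>d.
\end{equation}
These entire functions are not identically zero, so no $y-\ell_j(x)$ vanishes identically on $Y$. Hence \eqref{eq:example} expresses $t$ as a rational function of $f$. It follows that $f$ is nondegenerate, and that $T_f(\rho)\geqslant c\rho^n$ for some $c>0$ and all large $\rho$.

If $s=d$, the functions \eqref{eq:resultants} have no zeros, and $f$ omits all $d+n$ hyperplanes. Suppose that $s=2d-1$. The roots of \eqref{eq:example} are locally bounded in $z$, so the norm of $y-\ell_j(x)$ from $Y$ to $\CC$ divides the corresponding function in \eqref{eq:resultants}. The zeros of the latter are those of a polynomial in $x$, and have counting function $O(\rho^{n-1})$. Thus all $2d+n-1$ hyperplanes have defect $1$.
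\end{proof}

\section{Plane curves}\label{sec:plane}

Proposition~\ref{prop:degree} does not apply to divisors with arbitrary singularities. In the plane we replace it by an estimate for the curves that lie over one-parameter subgroups of $G$.

\subsection{An auxiliary curve}
Let $C_0,\dots,C_l\subset\PP^2$ be distinct irreducible curves. Choose forms $Q_0,\dots,Q_l$ of a common degree $e$ with these zero sets. Let $B$ be a smooth projective curve, possibly disconnected. Let $\phi\colon B\to\PP^2$ be a morphism with $\Delta=\deg\phi^*\calO(1)>0$ that maps no component into $\bigcup C_\alpha$. For $v\in B$ put
\[
c_{v,\alpha}=\frac{\ord_v\phi^*Q_\alpha}{e\Delta}.
\]
These are nonnegative rational numbers, and $\sum_vc_{v,\alpha}=1$ for each $\alpha$.

\begin{lemma}\label{lem:auxiliary}
There is a countable union of curves $\mathcal E\subset\PP^2$, depending only on the $Q_\alpha$, with the following property. Suppose that $\phi$ maps no component of $B$ into $\mathcal E$. Let $S\subset B$ be finite, and choose indices $\alpha(v)\neq\beta(v)$ for each $v\in S$. Then
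\[
\sum_{v\in S}c_{v,\alpha(v)}\,c_{v,\beta(v)}\leqslant1.
\]
\end{lemma}
\begin{proof}
Write $c_v=c_{v,\alpha(v)}$ and $c_v'=c_{v,\beta(v)}$, and discard the points with $c_vc_v'=0$. Then $\phi(v)\in C_{\alpha(v)}\cap C_{\beta(v)}$ for all $v\in S$. Suppose that $\sigma=\sum c_vc_v'>1$.

Let $A_v$ be the local ring of $\PP^2$ at $\phi(v)$, and let $g_v,g_v'\in A_v$ be dehomogenizations of $Q_{\alpha(v)}$ and $Q_{\beta(v)}$. For a large integer $k$, let $J_v\subset A_v$ be the ideal generated by the monomials $g_v^i(g_v')^j$ with
\[
e(ic_v+jc_v')>k\,c_vc_v'/\sigma.
\]
The number of pairs $(i,j)$ of nonnegative integers that violate this inequality is $k^2c_vc_v'/(2e^2\sigma^2)+O(k)$. Add the corresponding monomials to $J_v$ one at a time, in decreasing order of $i+j$. Each step enlarges the ideal by a quotient of $A_v/(g_v,g_v')$, which has length at most $e^2$ by B\'ezout's theorem. Therefore
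\[
\sum_{v\in S}\dim A_v/J_v\leqslant\frac{k^2}{2\sigma}+O(k)<\binom{k+2}{2}
\]
for large $k$. So some nonzero form $\Psi$ of degree $k$ has its germ in $J_v$ for every $v$. It satisfies $\ord_v\phi^*\Psi>k\Delta c_vc_v'/\sigma$, and these orders add up to more than $k\Delta=\deg\phi^*\calO(k)$. Hence $\phi^*\Psi$ vanishes on a component of $B$.

The ideals $J_v$ depend only on $k$ and on the finite list of data $(\phi(v),\alpha(v),\beta(v),c_v,c_v')$. There are countably many such lists. Fix one form $\Psi$ for each list with $\sigma>1$, and let $\mathcal E$ be the union of their zero sets.
\end{proof}

\subsection{Proof of Theorem~\ref{main-plane}}
Assume that we are in Setup~\ref{setup} and that $r>m(2d+1)/2$. Replacing each $D_i$ by one of its irreducible components preserves the hypotheses. Let $C_0,\dots,C_l$ be the distinct curves that then occur, and let $w_\alpha$ be the number of indices $i$ with $D_i=C_\alpha$. Thus $\sum w_\alpha=r$, and the curves through any one point have total weight at most $m$. Since $r>m$, we have $l\geqslant1$. Since plane curves meet, $w_\alpha+w_\beta\leqslant m$ for $\alpha\neq\beta$. Number the curves so that $w_0$ is the largest weight. Then $w_\alpha\leqslant m/2$ for all $\alpha\neq0$.

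\smallskip
\noindent\textbf{Step 1: a curve with at most $2d$ points at infinity.}
A cycle of degree $d$ meets at most $dm<r$ of the $D_i$. So Proposition~\ref{prop:toric} gives a toric family $(G,W,p,q)$. The norm of $q^*(Q_\alpha/Q_0)$ is a constant multiple of a character $\chi_\alpha$, and these characters generate a group of rank at least $2$. Choose a cocharacter $\mu\colon\Gm\to G$ such that the integers $\langle\chi_\alpha,\mu\rangle$ take both signs.

Choose a point $g\in G$ over which $p$ is \'etale, and such that $q(p^{-1}(g))$ is disjoint from $\mathcal E$. This excludes only countably many proper closed subsets of $G$. Consider the curve
\[
\{(t,w)\in\Gm\times W: p(w)=g\mu(t)\},
\]
and let $B$ be the smooth projective model of the union of its components that dominate $\Gm$. The coordinate $t$ defines a map $B\to\PP^1$ of degree $d$, and $q$ defines a map $\phi\colon B\to\PP^2$. Every component of $B$ has a point over $t=1$, so none is mapped into $\mathcal E$. The preimage of $\bigcup C_\alpha$ lies in the set $S$ of points over $t=0$ and $t=\infty$, and $|S|\leqslant2d$.

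The norm of $\phi^*(Q_\alpha/Q_0)$ from $B$ to $\PP^1$ is a constant multiple of $t^{\langle\chi_\alpha,\mu\rangle}$. Hence
\[
\langle\chi_\alpha,\mu\rangle=\sum_{t(v)=0}\ord_v\phi^*(Q_\alpha/Q_0)=-\sum_{t(v)=\infty}\ord_v\phi^*(Q_\alpha/Q_0).
\]
As both signs occur, $\phi^*Q_0$ has a zero over $0$ and a zero over $\infty$. In particular $\Delta>0$, and the set $S_0=\{v\in S:c_{v,0}>0\}$ has at least two elements.

\smallskip
\noindent\textbf{Step 2: local estimates.}
For $v\in S$ put $r_v=\sum_\alpha w_\alpha c_{v,\alpha}$, so that $r=\sum_{v\in S}r_v$. Let $c_v\geqslant c_v'$ be the two largest terms of the list $c_{v,0},\dots,c_{v,l}$. Lemma~\ref{lem:auxiliary} gives
\begin{equation}\label{eq:global}
\sum_{v\in S}(1+c_vc_v')\leqslant2d+1.
\end{equation}
We will use the inequality $x+y\leqslant1+xy$ for $x,y\in[0,1]$.

The curves with $c_{v,\alpha}>0$ pass through $\phi(v)$, so their total weight is at most $m$. If each of them has weight at most $m/2$, then
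\begin{equation}\label{eq:light}
r_v\leqslant\frac m2(c_v+c_v')\leqslant\frac m2(1+c_vc_v').
\end{equation}
When $w_0\leqslant m/2$, this applies to every $v$, and \eqref{eq:global} gives $r\leqslant m(2d+1)/2$, a contradiction.

It remains to treat $w_0=m/2+\eta$ with $\eta>0$. Then \eqref{eq:light} holds for $v\notin S_0$. For $v\in S_0$, the curves through $\phi(v)$ other than $C_0$ have total weight at most $m/2-\eta$. With $c_v^*=\max_{\alpha\neq0}c_{v,\alpha}$ we have $c_{v,0}c_v^*\leqslant c_vc_v'$, and so
\[
r_v\leqslant2\eta\,c_{v,0}+\Big(\frac m2-\eta\Big)(c_{v,0}+c_v^*)\leqslant2\eta\,c_{v,0}-\eta+\frac m2(1+c_vc_v').
\]
Summing over $S$ and using \eqref{eq:global} and Step~1, we obtain
\[
r\leqslant2\eta-\eta|S_0|+\frac m2(2d+1)\leqslant\frac m2(2d+1).
\]
This contradiction proves the theorem.\qed

\section{Questions and Problems}\label{sec:questions}

\subsection{Analytic questions}
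Proposition~\ref{prop:degree} matches the examples of Section~\ref{sec:extremal} exactly. The constant $c_n$ enters only in the reduction to a toric family, and we have not tried to optimize it.

\begin{question}
For $n\geqslant2$, can a nondegenerate $d$-valued curve in $\PP^n$ omit $d+n+1$ hyperplanes in general position?
\end{question}

The answer is negative for $d=1$ and for $(n,d)=(2,2)$. The first cases that we cannot decide are $(n,d)=(2,3)$ and $(3,2)$, each with six hyperplanes.

Generality of the hyperplanes is used only in case~\eqref{case:small} of Theorem~\ref{thm:dichotomy}. For a special arrangement, a line may meet many strata of codimension two, and then the norms can have common zeros on $\Sigma_d$.

\begin{question}
Do the upper bounds in Theorems~\ref{main-omitted} and~\ref{main-defects} hold for all collections of hyperplanes in general position, possibly with a larger constant $c_n$?
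\end{question}

\subsection{Arithmetic questions}
Levin's conjecture predicts that integral points of degree at most $d$ are not Zariski dense in the complement of $2d+n$ hyperplanes in general position. Theorem~\ref{main-omitted} suggests that about half as many should suffice. To transfer our proof one would need arithmetic counterparts of Theorem~\ref{thm:NWY} and of inequality~\eqref{eq:SMT}.

\begin{question}
Let $n\geqslant2$, and consider more than $d+c_n$ general hyperplanes in $\PP^n$ over a number field. Can a set of integral points of degree at most $d$ on their complement be Zariski dense?
\end{question}

\begin{thebibliography}{NWY07}

\bibitem[AH91]{AH}
D.~Abramovich and J.~Harris, \emph{Abelian varieties and curves in $W_d(C)$}, Compositio Math. \textbf{78} (1991), 227--238.

\bibitem[BCD14]{BCD}
F.~Bastianelli, R.~Cortini, and P.~De~Poi, \emph{The gonality theorem of Noether for hypersurfaces}, J. Algebraic Geom. \textbf{23} (2014), 313--339.

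\bibitem[Car33]{Cartan}
H.~Cartan, \emph{Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions holomorphes donn\'ees}, Mathematica (Cluj) \textbf{7} (1933).

\bibitem[Edm65]{Edmonds}
J.~Edmonds, \emph{Minimum partition of a matroid into independent subsets}, J. Res. Nat. Bur. Standards \textbf{69B} (1965), 67--72.

\bibitem[Ere02]{Eremenko}
A.~Eremenko, \emph{Value distribution and potential theory}, Proceedings of the International Congress of Mathematicians (Beijing, 2002), Vol.~II.

\bibitem[ES92]{ES}
A.~Eremenko and M.~Sodin, \emph{Distribution of values of meromorphic functions and meromorphic curves from the standpoint of potential theory}, St. Petersburg Math. J. \textbf{3} (1992), 109--136.

\bibitem[Gri72]{Griffiths}
P.~Griffiths, \emph{Holomorphic mappings: survey of some results and discussion of open problems}, Bull. Amer. Math. Soc. \textbf{78} (1972), 374--382.

\bibitem[GHX26]{GHX}
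B.~Guo, L.~Hou, and S.-Y.~Xie, \emph{Entire curves on surfaces of log general type}, preprint, arXiv:2612.24584.

\bibitem[KV22]{KV}
B.~Kadets and I.~Vogt, \emph{Subspace configurations and low degree points on curves}, arXiv:2208.01067.

\bibitem[Kaw81]{Kawamata}
Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981), 253--276.

\bibitem[Lev09]{Levin}
A.~Levin, \emph{Generalizations of Siegel's and Picard's theorems}, Ann. of Math. (2) \textbf{170} (2009), 609--655; arXiv:math/0503699.

\bibitem[Mum69]{Mumford}
D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. \textbf{9} (1969), 195--204.

\bibitem[NT20]{NT}
U.~Nagel and B.~Trok, \emph{Segre's regularity bound for fat point schemes}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{20} (2020).

\bibitem[Nog81]{Noguchi}
J.~Noguchi, \emph{Lemma on logarithmic derivatives and holomorphic curves in algebraic varieties}, Nagoya Math. J. \textbf{83} (1981), 213--233.

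\bibitem[NW02]{NW}
J.~Noguchi and J.~Winkelmann, \emph{Holomorphic curves and integral points off divisors}, Math. Z. \textbf{239} (2002), 593--610.

\bibitem[NWY07]{NWY}
J.~Noguchi, J.~Winkelmann, and K.~Yamanoi, \emph{Degeneracy of holomorphic curves into algebraic varieties}, J. Math. Pures Appl. \textbf{88} (2007), 293--306.

\bibitem[Ru00]{Ru}
M.~Ru, \emph{Algebroid functions, Wirsing's theorem and their relations}, Math. Z. \textbf{233} (2000), 137--148.

\bibitem[SMT26]{SMT}
\emph{A sharp second main theorem for entire curves on surfaces}, preprint, arXiv:2612.40979.

\bibitem[Sto83]{Stoll}
W.~Stoll, \emph{The Ahlfors--Weyl theory of meromorphic maps on parabolic manifolds}, Value distribution theory (Joensuu, 1981), Lecture Notes in Math. 981, Springer, 1983, 101--219.

\bibitem[Val31]{Valiron}
G.~Valiron, \emph{Sur la d\'eriv\'ee des fonctions alg\'ebro\"ides}, Bull. Soc. Math. France \textbf{59} (1931), 17--39.

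\bibitem[Voj11]{Vojta}
P.~Vojta, \emph{Diophantine approximation and Nevanlinna theory}, Arithmetic geometry, Lecture Notes in Math. 2009, Springer, 2011, 111--224.

\end{thebibliography}
\end{document}
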